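\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ad}{Ad}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Bc{{\mathcal B}}
\def\Lc{{\mathcal L}}
\def\afrak{{\mathfrak a}}
\def\ufrak{{\mathfrak u}}
\def\ii{{\mathrm i}}
\def\half{\tfrac12}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title{The Martin boundary of the quantum Toda lattice\\ and the Peterson variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all positive eigenfunctions of the quantum Toda Hamiltonian, in every Lie type. The minimal ones are the Whittaker functions, together with one function for each boundary point of the totally nonnegative Peterson variety, taken in its affine chart.

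The reason is that the Whittaker process extends to a Feller diffusion on this space. Each stratum corresponds to a partial flag manifold. Over a point of the stratum, the canonical measure of the process is the one given by Rietsch's Landau--Ginzburg potential for that manifold. These measures form one continuous family, whose mixtures are stable under convolution.

We deduce a positive product formula for any two parabolic Whittaker functions. We also classify the entrance laws of the Whittaker process, and all Markov kernels and semigroups diagonalized by Whittaker functions.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\afrak\approx\R^r$ be a Euclidean space carrying a reduced crystallographic root system, with simple roots $(\alpha_i)_{i\in I}$, fundamental weights $(\omega_i)_{i\in I}$, Weyl group $W$ and open chamber $C$. The quantum Toda Hamiltonian is
$$H=\half\nabla^2-V,\qquad V(\lambda)=\sum_{i\in I}\half|\alpha_i|^2e^{-\alpha_i(\lambda)}.$$
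It generates a Brownian motion which is killed at a high rate outside $C$. The positive solutions of $Hu=Eu$ describe the ways of conditioning this motion, and the minimal ones form the minimal Martin boundary. We compute this boundary, and find in it the mirrors of all partial flag manifolds.

\paragraph{Hard walls:}
If $V$ is replaced by a Dirichlet condition on $\partial C$, the boundary has two parts: the points of the walls, and the directions to infinity inside $\bar C$. Conditioning on a direction gives Brownian motion in the Weyl chamber, which can be started from any point of $\bar C$. Biane, Bougerol and O'Connell \cite{BBO} obtained this process from the Littelmann path model. In that setting the walls are the singular highest weights, and correspond to partial flag manifolds.

\paragraph{Soft walls:}
The Doob transform of $H$ by a Whittaker function $\psi_\mu$ is the Whittaker process. It was realized as a path transform of Brownian motion by Matsumoto and Yor \cite{MY} in rank one, by O'Connell \cite{OC} in type $A$, and by Chhaibi \cite{Chh} in general. Chhaibi showed that the accompanying random element of a geometric crystal is distributed according to the Landau--Ginzburg potential of the complete flag manifold. He also showed that the process can be started from infinity along one direction.

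Since $V$ is finite everywhere, it is not clear what replaces the walls. The answer is given by the coordinates $y_i=e^{\omega_i(\lambda)}$, which identify $\afrak$ with the interior of the orthant
$$Y:=[0,\infty)^I.$$
By theorems of Rietsch \cite{R03} and Lam--Rietsch \cite{LR}, this orthant parametrizes the totally nonnegative part of the centralizer of a principal nilpotent element, which is an affine chart of the Peterson variety. Its faces are the spaces of positive quantum parameters of the partial flag manifolds. This explains our terminology, and is not used in the proofs.

\paragraph{Results:}
\begin{itemize}
\item The minimal positive solutions of $Hu=Eu$ are the $\psi_\mu$ with $|\mu|^2=2E$, and one Green function for each point of $\partial Y$ (Theorem \ref{thm:martin}).
\item The Landau--Ginzburg measures of all partial flag manifolds form a continuous family indexed by $Y$. They define a commutative convolution on $Y$ (Theorem \ref{thm:completion}).
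\item The Whittaker process is a Feller diffusion on $Y$, and its entrance laws are in bijection with the probability measures on $Y$ (Theorem \ref{thm:process}).
\item Markov kernels diagonalized by Whittaker functions are also in bijection with the probability measures on $Y$. Their semigroups obey a L\'evy--Khintchine formula (Theorem \ref{thm:bochner}).
\end{itemize}
Chhaibi asks why mirror symmetry appears in this probabilistic setting. We answer only part of that question. The potential theory of $H$ produces the quantum parameters and the potentials of all flag manifolds, but we compute no Gromov--Witten invariants. For the mirror theorem itself, see \cite{Chow}.

\paragraph{Earlier work:}
The potentials are due to Rietsch \cite{R08} and Berenstein--Kazhdan \cite{BK}. Their Laplace transforms, the parabolic Whittaker functions, appear in \cite{GLO} and \cite{Lam}. The product formula for two interior points of $Y$ is in Chhaibi's thesis \cite{thesis}. Rank one convolutions of this kind, with their L\'evy processes, are studied in \cite{SGY}. Examples of Markov chains diagonalized by Whittaker functions come from the polymer models of \cite{COSZ} and \cite{OO}. For Martin boundaries of symmetric spaces, see \cite{GJT}.

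We borrow three ideas. The analysis of relevant double cosets comes from the theory of Kloosterman integrals \cite{JR}. The use of commuting translations is that of Choquet and Deny \cite{Deny}. Mass coming from infinity is excluded in the manner of Widder \cite{Widder}.

\section{Preliminaries}
\label{section:preliminaries}

\subsection{Lie theory and total positivity}

Let $G$ be the group of real points of the split simply connected group with the given root system, and let $e_i,f_i$ be Chevalley generators. The lower and upper unipotent subgroups are $N$ and $U$, and $B:=Ne^{\afrak}$. The Lie algebra of $U$ is $\ufrak$. We put $x_i(t)=\exp(te_i)$ and $\rho=\sum_i\omega_i$, and define $\rho^\vee\in\afrak$ by $\alpha_i(\rho^\vee)=1$. The additive character $\chi:U\to\R$ is given by $\chi(x_i(t))=t$. Its differential is also written $\chi$.

In the copy of $SL_2$ attached to $i$, set
\begin{equation}
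\label{eq:beta}
\bar s_i=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\beta_i(t)=\begin{pmatrix}t&0\\1&t^{-1}\end{pmatrix}=x_i(t)\,\bar s_i\,x_i(t^{-1}).
\end{equation}
Reduced words give representatives $\bar w$ of the elements of $W$. If $w\alpha_i=\alpha_j$, then $\Ad(\bar w)e_i=e_j$. The longest element of the parabolic subgroup attached to $J\subset I$ is $w_J$, and $w_0=w_I$.

For $b=ne^x\in B$, let $\varphi_i(b)$ be the coefficient of $f_i$ in $\log n$, and put
$$\wt(b)=x,\qquad a_i(b)=e^{\alpha_i(x)/2},\qquad \kappa_i=a_i\varphi_i .$$
Let $\Delta_i(g)$ be the highest diagonal coefficient of $\bar w_0^{-1}g$ in the $i$-th fundamental representation. The map $\Delta=(\Delta_i)_{i\in I}$ is invariant under $U$ on both sides.

Let $N_{\ge0}$ be the monoid generated by the $\exp(tf_i)$ with $t\ge0$, and let $\Bc=N_{\ge0}e^\afrak$. We use the following facts from \cite{Lusztig} and \cite{BZ}.
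\begin{itemize}
\item[(T1)] The monoid $\Bc$ is closed in $B$. It is the disjoint union over $w\in W$ of the cells
$$\{\beta_{i_1}(t_1)\cdots\beta_{i_\ell}(t_\ell)e^\lambda : t_j>0,\ \lambda\in\afrak\},$$
where $(i_1,\dots,i_\ell)$ is any reduced word for $w$. The cell of $w_0$ is a two-sided ideal.
\item[(T2)] Each $n\in N_{\ge0}$ is a product of at most $\ell(w_0)$ factors $\exp(tf_i)$, with $0\le t\le\varphi_i(n)$.
\item[(T3)] The value of $\Delta_i$ on a product of factors $\exp(t_kf_{j_k})$ is a polynomial in the $t_k$ with nonnegative coefficients. Hence $\Delta(\Bc)\subset Y$, and
\begin{equation}
\label{eq:monotone}
\Delta_i(bb')\ge\Delta_i(b)\,e^{\omega_i(\wt b')}\qquad(b,b'\in\Bc).
\end{equation}
\end{itemize}

\subsection{Landau--Ginzburg potentials}

Fix $y\in Y$. Let $J=\{j:y_j=0\}$ and $w=w_0w_J$. Let $\lambda\in\afrak$ be the unique point with $\alpha_j(\lambda)=0$ for $j\in J$ and $e^{\omega_i(\lambda)}=y_i$ for $i\notin J$. Given a reduced word for $w$, define
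$$\Bc_y=\{\beta_{i_1}(t_1)\cdots\beta_{i_\ell}(t_\ell)e^\lambda:t_j>0\},\qquad
\omega_y=\prod_{j=1}^{\ell}\frac{dt_j}{t_j}.$$
By \eqref{eq:beta} and (T1), $\Bc_y=\Bc\cap U\bar we^\lambda U$. Since $\bar w_0^{-1}\bar w=\bar w_J^{-1}$, we have $\Delta=y$ on this set. The superpotential is
$$f_B(u\,\bar we^\lambda u')=\chi(u)+\chi(u').$$
It is well defined. Indeed, $\ufrak\cap\Ad(\bar we^\lambda)^{-1}\ufrak$ is generated by the $e_j$ with $j\in J$, and $\Ad(\bar we^\lambda)$ sends these to Chevalley generators.

The measure $e^{-f_B}\omega_y$ is the positive part of Rietsch's mirror for the partial flag manifold of type $J$ of the Langlands dual group. For $y=0$ it is the Dirac mass at the identity. From now on we identify $\afrak$ with the interior of $Y$, and write $|y|=\max_iy_i$.

\subsection{Whittaker functions and processes}

For $\lambda\in\afrak$ and $\mu\in\afrak\otimes\mathbb C$, the Whittaker function is
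$$\psi_\mu(\lambda)=\int_{\Bc_\lambda}e^{\langle\mu,\wt\rangle-f_B}\,\omega_\lambda .$$
Let $X$ be a standard Brownian motion in $\afrak$, and $X^{(\mu)}_t=X_t+\mu t$ for real $\mu$. Define $B_t^{(\mu)}=N_te^{X^{(\mu)}_t}$, where
$$\dot N_t=N_t\sum_i\half|\alpha_i|^2e^{-\alpha_i(X_t^{(\mu)})}f_i,\qquad N_0=1.$$
This process has independent stationary increments in $\Bc$, and lies in the cell of $w_0$ for $t>0$.

We use the following results of \cite{Chh}. By Brownian scaling on each simple factor, they hold for any $W$-invariant scalar product.
\begin{itemize}
\item[(F1)] The integral $\psi_\mu$ converges, is $W$-invariant in $\mu$, and satisfies $H\psi_\mu=\half|\mu|^2\psi_\mu$ for real $\mu$. For $\mu\in C$ there is $c_\mu>0$ such that
$$\psi_\mu(\lambda)=c_\mu e^{\langle\mu,\lambda\rangle}\,\E\exp\Big(-\int_0^\infty V(\lambda+X^{(\mu)}_t)\,dt\Big).$$
\item[(F2)] Let $b$ be either the identity, or independent of $X$ with law $\psi_\mu(\lambda)^{-1}e^{\langle\mu,\wt\rangle-f_B}\omega_\lambda$. Then $\Lambda_t=\Delta(bB^{(\mu)}_t)$, $t>0$, is the diffusion on $\afrak$ with generator $\Lc_\mu=\half\nabla^2+\nabla\log\psi_\mu\cdot\nabla$. Given $\Lambda_t=\lambda'$, the law of $bB_t^{(\mu)}$ is proportional to $e^{\langle\mu,\wt\rangle-f_B}\omega_{\lambda'}$.
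\item[(F3)] There are coordinates on $\Bc_\lambda$ in which $\omega_\lambda$ is Lebesgue measure, $\wt$ is affine, and $f_B$ is a positive combination of exponentials of linear forms in the coordinates and $\lambda$.
\item[(F4)] The Sch\"utzenberger anti-automorphism of $B$ preserves each $\Bc_\lambda$ and its measure $e^{-f_B}\omega_\lambda$.
\end{itemize}
The diffusion in (F2) is the \emph{Whittaker process with drift $\mu$}. For $\mu\in C$, (F1) shows that it is the process $\lambda+X^{(\mu)}$ reweighted by $\exp(-\int_0^\infty V)$. By (F3) and Pr\'ekopa's theorem, $\psi_0$ is log-concave, and so is the image of $e^{-f_B}\omega_\lambda$ under $\wt$.

In Section \ref{section:dynamics} only, we also use the Plancherel theorem for the Toda lattice \cite{STS,Wallach}. See \cite{BOC} for the identification of $\psi_\mu$ with the class one Whittaker function.
\begin{itemize}
\item[(F5)] The kernel of $e^{tH}$ is $\int_\afrak e^{-t|\xi|^2/2}\psi_{\ii\xi}(\lambda)\psi_{-\ii\xi}(\lambda')s(\xi)\,d\xi$, where $s\ge0$ has at most exponential growth.
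\end{itemize}

\section{Main results}
\label{section:main}

\subsection{All flag manifolds in one family}

\begin{thm}
\label{thm:completion}
For every $y\in Y$, the measure $e^{-f_B}\omega_y$ is finite. Let $K_y$ be its normalization, and put $\Psi_\mu(y)=\int e^{\langle\mu,\wt\rangle}dK_y$.
\begin{itemize}
\item[(i)] The map $y\mapsto K_y$ is weakly continuous on $Y$. For each complex $\mu$, the function $\Psi_\mu$ is finite and continuous on $Y$.
\item[(ii)] For $y,y'\in Y$, there is a unique probability measure $\delta_y\star\delta_{y'}$ on $Y$ such that
$$K_y*K_{y'}=\int_YK_z\,(\delta_y\star\delta_{y'})(dz).$$
The product $\star$ is associative, commutative and weakly continuous, with unit $\delta_0$.
\end{itemize}
\end{thm}

Thus $\psi_\mu/\psi_0$ has a limit at every point of $\partial Y$, along every approach. The limit is a normalized parabolic Whittaker function. Taking Laplace transforms in (ii) gives the product formula
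$$\Psi_\mu(y)\,\Psi_\mu(y')=\int_Y\Psi_\mu(z)\,(\delta_y\star\delta_{y'})(dz).$$

\begin{example}
Take $G=SL_{r+1}$ and $y=(0,\dots,0,s^r)$. Then $\Bc_y$ consists of the lower bidiagonal matrices with subdiagonal entries $s$ and positive diagonal entries $sd_0,\dots,sd_r$. Here $f_B=d_0+\dots+d_r$ and $d_0\cdots d_r=s^{-r-1}$. This is the mirror of $\P^r$.
\end{example}

\subsection{The entrance boundary}

For $\mu\in\afrak$, put $K^\mu_y=e^{\langle\mu,\wt\rangle}K_y/\Psi_\mu(y)$.

\begin{thm}
\label{thm:process}
Let $y\in Y$, and let $b$ be independent of $X$ with law $K_y^\mu$.
\begin{itemize}
\item[(i)] The process $\Lambda_t=\Delta(bB_t^{(\mu)})$ is a continuous Feller process on $Y$, started at $y$. For $t>0$ it stays in $\afrak$ and is the Whittaker process with drift $\mu$. Given $(\Lambda_s)_{s\le t}$, the law of $bB_t^{(\mu)}$ is $K^\mu_{\Lambda_t}$.
\item[(ii)] Let $Q^\mu_t$ be its semigroup. If probability measures $(n_t)_{t>0}$ on $\afrak$ satisfy $n_sQ^\mu_t=n_{s+t}$, then $n_t=nQ^\mu_t$ for a unique probability measure $n$ on $Y$.
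\end{itemize}
\end{thm}

\subsection{The Martin boundary}

Write $Q_t=Q_t^0$. For $E\ge0$ and $y\in\partial Y$, define $g_E(y,\cdot)$ by
$$g_E(y,\lambda)\,\psi_0(\lambda)\,d\lambda=\int_0^\infty e^{-Et}Q_t(y,d\lambda)\,dt .$$
Let $S_E=\{\mu\in\bar C:|\mu|^2=2E\}$.

\begin{thm}
\label{thm:martin}
For $E<0$, the equation $Hu=Eu$ has no positive solution on $\afrak$. For $E\ge0$, each $g_E(y,\cdot)$ with $y\in\partial Y$ is a positive solution, and every positive solution has the form
\begin{equation}
\label{eq:martin}
u=\int_{S_E}\psi_\mu\,\sigma(d\mu)+\int_{\partial Y}g_E(y,\cdot)\,m(dy)
\end{equation}
for a unique finite measure $\sigma$ and a unique Radon measure $m$. In particular, the minimal Martin boundary is in bijection with $S_E\sqcup\partial Y$.
\end{thm}

In rank one, the two terms are the Bessel functions $K$ and $I$. In higher rank, the equation involves $H$ alone, and not the higher Toda Hamiltonians.

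\subsection{Markov dynamics diagonalized by Whittaker functions}

For a probability measure $m$ on $Y$ and $\xi\in\afrak$, put $\widehat m(\xi)=\int\Psi_{\ii\xi}\,dm$. Put also $\theta(y)=\int(1\wedge|\wt|^2)\,dK_y$.

\begin{thm}
\label{thm:bochner}
\begin{itemize}
\item[(i)] A Markov kernel $P$ on $\afrak$ has every $\Psi_{\ii\xi}$ as an eigenfunction if and only if $P(\lambda,\cdot)=\delta_\lambda\star m$ for a probability measure $m$ on $Y$. The measure $m$ is unique, and the eigenvalue is $\widehat m(\xi)$.
\item[(ii)] There is a Markov semigroup on $\afrak$ with $P_t\Psi_{\ii\xi}=e^{-t\eta(\xi)}\Psi_{\ii\xi}$ if and only if
$$\eta(\xi)=\half q(\xi)+\int_{Y\setminus\{0\}}\big(1-\Psi_{\ii\xi}(y)\big)\,\Pi(dy),$$
where $q$ is a nonnegative $W$-invariant quadratic form and $\Pi$ is a positive measure with $\int\theta\,d\Pi<\infty$.
\end{itemize}
\end{thm}

No group appears in the hypothesis of (i). The conclusion says that the chain is nevertheless the highest weight of a random walk on $\Bc$, with step law $\int K_y\,m(dy)$.

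\subsection{Outline of the paper}

\begin{itemize}
\item Section \ref{section:canonical} describes the measures $K_y$ by $r$ first order identities. These identities pass to weak limits and to convolutions.
\item Section \ref{section:estimate} bounds the moments of $K_\lambda$ uniformly up to $\partial Y$, by induction on the rank. This replaces a Laplace analysis in every direction.
\item Section \ref{section:completion} deduces Theorems \ref{thm:completion} and \ref{thm:process}.
\item Sections \ref{section:martin} and \ref{section:dynamics} prove Theorems \ref{thm:martin} and \ref{thm:bochner}.
\end{itemize}

\section{Canonical measures}
\label{section:canonical}

\subsection{First order identities}

For $Z\in\ufrak$, let $L_Z$ and $R_Z$ be the derivatives along $e^{tZ}g$ and $ge^{tZ}$. For $b\in B$, the element $\Ad(b^{-1})e_i-a_i(b)^{-2}e_i$ lies in the Lie algebra of $B$. Hence the vector field
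$$V_i=a_iL_{e_i}-a_i^{-1}R_{e_i}$$
is tangent to $B$. Put
$$D_i=V_i-(a_i-a_i^{-1})=a_i(L_{e_i}-1)-a_i^{-1}(R_{e_i}-1).$$

\begin{definition}
A Radon measure $\nu$ on $\Bc$ is \emph{canonical} if $\nu(D_iF)=0$ for all $i\in I$ and $F\in C_c^\infty(B)$.
\end{definition}

Mixtures and weak limits of canonical probability measures are canonical.

The flow of $V_i$ is a time change of the crystal action of \cite{BK}. To compute it, write $b$ as a product of three factors: an element of $N\cap\ker\varphi_i$, the matrix $\left(\begin{smallmatrix}a_i&0\\ \kappa_i&1/a_i\end{smallmatrix}\right)$ in the $i$-th copy of $SL_2$, and a torus element commuting with that copy. The subgroup $N\cap\ker\varphi_i$ is normalized by this $SL_2$. A $2\times2$ computation then gives the flow
\begin{equation}
\label{eq:flow}
\Phi_s(b)=x_i\Big(a_i\frac{e^{\kappa_is}-1}{\kappa_i}\Big)\;b\;x_i\Big(\frac{e^{-\kappa_is}-1}{a_i\kappa_i}\Big),
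\end{equation}
extended by continuity to $\kappa_i=0$. It is complete, preserves $\kappa_i$ and the double cosets of $U$, and multiplies $a_i$ by $e^{\kappa_is}$.

We shall use the following general remark. Let $Z$ be a smooth vector field with flow $\Phi$, and $c$ a smooth function. Let $\nu$ be a Radon measure carried by a closed invariant set on which $Z$ is complete. Then $\nu(ZF-cF)=0$ for all test functions $F$ if and only if
\begin{equation}
\label{eq:quasi}
\nu(T_sF)=\nu(F),\qquad T_sF:=e^{-\int_0^sc\circ\Phi_u\,du}\;F\circ\Phi_s,
\end{equation}
for all $s$ and all Borel $F\ge0$. Indeed, $\partial_sT_sF=(Z-c)T_sF$. If $F$ is a test function, then $T_sF$ agrees with a test function near the invariant set.

\begin{lemma}
\label{lemma:rankone}
Let $\nu$ be a canonical probability measure.
\begin{itemize}
\item[(i)] Given $\kappa_i=\kappa>0$, the variable $\log a_i$ has density proportional to $e^{-2\cosh(x)/\kappa}$.
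\item[(ii)] For every integer $k\ge1$, we have $\nu(\varphi_i^k)\le k^{-k}\,\nu(a_i^{-2k})$.
\item[(iii)] For every $M$, we have $\nu(|\wt|\le M,\ |\Delta|\ge R)\to0$ as $R\to\infty$, uniformly in $\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop the index $i$. Apply \eqref{eq:quasi} to $g(\kappa)h(a)$, with $g,h\in C_c^\infty(0,\infty)$, and differentiate at $s=0$. Conditionally on $\kappa>0$, we get
$$\E[\kappa a\,h'(a)]=\E[(a-a^{-1})h(a)].$$
This is a first order equation for the conditional law, and its solution is (i).

By (i), the same identity holds for $h(a)=a^{-k}$. Multiplying it by $\kappa^{k-1}$ gives $k\,\E[\varphi^k]\le\E[a^{-2}\varphi^{k-1}]$, conditionally on $\kappa$. H\"older's inequality gives (ii).

By (T2), the set $\{|\wt|\le M,\ \max_i\kappa_i\le R'\}$ is compact, so $\Delta$ is bounded on it. By (i), the conditional density of $\log a_i$ is $O(1/\log R')$ when $\kappa_i>R'$. This proves (iii).
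\end{proof}

\begin{lemma}
\label{lemma:convolution}
The convolution of two canonical probability measures is canonical.
\end{lemma}

\begin{proof}
Fix $i$ and drop it. On $B\times B$, use primes and double primes for the two factors, and set
$$\widehat V=a''V'+(a')^{-1}V'',\qquad \widehat D=a''D'+(a')^{-1}D''.$$
By Fubini's theorem, $\nu'\otimes\nu''$ annihilates $\widehat DF$ for every test function $F$.

On functions of the product $b'b''$, the derivative $R'_{e_i}$ equals $L''_{e_i}$. The middle terms of $\widehat D$ therefore cancel. So multiplication sends $\widehat V$ to $V$ and $\widehat D$ to $D$.

It remains to check that $\widehat V$ is complete on the closed invariant set $\{\kappa',\kappa''\ge0\}$. Along its flow, the quantity
$$\kappa(b'b'')=\kappa'a''+\kappa''/a'$$
is constant. Its two nonnegative summands are the time derivatives of $\log a'$ and $\log a''$. Hence the coefficients of $\widehat V$ stay bounded in finite time, and completeness follows from that of $V$. Now \eqref{eq:quasi} holds for $\nu'\otimes\nu''$. Applying it to functions of $b'b''$ proves the lemma.
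\end{proof}

\subsection{Solving the identities}

\begin{proposition}
\label{prop:rigidity}
Each measure $e^{-f_B}\omega_y$ is canonical. Conversely, let $\nu$ be a canonical probability measure and $m=\Delta_*\nu$. Then $e^{-f_B}\omega_y$ is finite for $m$-almost every $y$, and $\nu=\int K_y\,m(dy)$.
\end{proposition}

\begin{proof}
\emph{Step 1: lifting to $G$.} The set $\Omega=BU\cong B\times U$ is open in $G$. For $F\in C_c^\infty(\Omega)$ and a Radon measure $\nu$ on $\Bc$, put
$$F^\sharp(g)=\int_UF(gu)e^{-\chi(u)}du,\qquad \tilde\nu(F)=\nu\big(e^{\rho(\wt)}F^\sharp\big).$$
Then $R_ZF^\sharp=\chi(Z)F^\sharp$ and $\tilde\nu(R_ZF)=\chi(Z)\tilde\nu(F)$ for $Z\in\ufrak$. The function $e^{\rho(\wt)}a_i^{-1}$ is killed by $V_i$, since $\rho(\alpha_i^\vee)=1$. Thus, on $B$,
$$D_i\big(e^{\rho(\wt)}a_i^{-1}F^\sharp\big)=e^{\rho(\wt)}\,(L_{e_i}F-F)^\sharp .$$
The restrictions of the $F^\sharp$ exhaust $C_c^\infty(B)$, and the $e_i$ generate $\ufrak$. So $\nu$ is canonical if and only if
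\begin{equation}
\label{eq:left}
\tilde\nu(L_ZF)=\chi(Z)\,\tilde\nu(F)\qquad\text{for all }Z\in\ufrak .
\end{equation}

\emph{Step 2: the invariant measure on a double coset.} Let $O=U\bar we^\lambda U$, with $w\in W$ and $\lambda\in\afrak$ arbitrary. It is a closed submanifold of $G$, with a $U\times U$-invariant measure $dg$. The quotient $O/U$ is the Schubert cell of $w$.

If $w=s_iw'$ is reduced, the map $(t,p)\mapsto x_i(t)\bar s_ip$ identifies this cell with the product of $\R$ and the cell of $w'$. The $U$-invariant measures correspond under this map. By \eqref{eq:beta} and induction, the parametrization $\beta_{i_1}(t_1)\cdots\beta_{i_\ell}(t_\ell)e^\lambda$ gives an open embedding into $O/U$, in which the invariant measure is
$$\prod_jdt_j=e^{\rho(\wt)-\rho(\lambda)}\prod_j\frac{dt_j}{t_j}.$$
By (T1), the set $O_+=(\Bc\cap O)U$ is then connected, open and closed in $O\cap\Omega$.

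For $\nu=e^{-f_B}\omega_y$, it follows that $\tilde\nu$ is a multiple of $e^{-f_B}dg$ on $O_+$. This measure satisfies \eqref{eq:left}, which proves the first assertion.

\emph{Step 3: the converse.} Disintegrate $\nu$ along the double cosets of $U$. The flows \eqref{eq:flow} preserve them, so by \eqref{eq:quasi} almost every conditional measure is canonical. We may therefore assume that $\nu$ is carried by one coset $O$ as in Step 2.

The fields $L_Z$ and $R_Z$ span the tangent spaces of $O$ and preserve $dg$. By Step 1, $\tilde\nu=h\,dg$ on $O_+$, where $h$ is smooth and
$$L_Zh=R_Zh=-\chi(Z)h .$$
Choose $g$ with $h(g)>0$. If $Z$ and $Z'=\Ad(g)Z$ both lie in $\ufrak$, then $R_Z=L_{Z'}$ at $g$, so $\chi(Z)=\chi(Z')$. As $\chi$ is $\Ad(U)$-invariant, the same holds with $\bar we^\lambda$ in place of $g$.

Let $J=\{j:w\alpha_j>0\}$, and take $Z=e_j$ with $j\in J$. We find that $w\alpha_j$ is simple and that $\alpha_j(\lambda)=0$. We claim that $ww_J$ sends every simple root to a negative root. This is clear for indices in $J$. For $i\notin J$, the negative root $w\alpha_i$ involves a simple root other than the $w\alpha_j$, and $ww_J\alpha_i$ has the same coefficient on that root. Hence $w=w_0w_J$.

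So $\Bc\cap O=\Bc_y$ for some $y\in Y$. The function $he^{f_B}$ is constant on the connected set $O_+$. By Step 2, $\nu$ is a multiple of $e^{-f_B}\omega_y$.
\end{proof}

\section{A uniform estimate}
\label{section:estimate}

On $\afrak$ we have $\Psi_\mu=\psi_\mu/\psi_0$. By (F1), the law of $\wt$ under $K_\lambda$ is $W$-invariant, hence centered. Thus $\Psi_\mu\ge1$ for real $\mu$.

\begin{proposition}
\label{prop:estimate}
For every $\mu\in\afrak$ and $R>0$, the function $\Psi_\mu$ is bounded on $\afrak\cap\{|y|\le R\}$. The same holds for $\int\|b\|\,e^{\langle\mu,\wt b\rangle}K_y(db)$, where the norm is taken in any finite dimensional representation.
\end{proposition}

\begin{proof}
The second assertion follows from the first, by (T2) and Lemma \ref{lemma:rankone}(ii). We prove the first by induction on the rank, the case of rank zero being trivial. Since $\Psi_\mu$ is convex and $W$-invariant in $\mu$, it suffices to treat $\mu=k\rho^\vee$ for all large $k$.

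\emph{Step 1: the case $|y|=R$.} Suppose that $y_i=R$. Write $\afrak=\afrak'\oplus\afrak''$ orthogonally, where $\afrak'$ is spanned by the $\alpha_j^\vee$ with $j\ne i$. Primes refer to the semisimple subgroup $G'$ attached to $I\setminus\{i\}$. The component $\lambda''$ is determined by $R$. The component $\lambda'$ stays in a bounded subset of the orthant $Y'$. The form $\eta=-\alpha_i|_{\afrak'}$ is a dominant integral weight of $G'$.

In (F1), use the terms of $V$ with $j\ne i$ to reweight the $\afrak'$-component of the Brownian motion. This gives
\begin{equation}
\label{eq:levi}
\psi_\mu(\lambda)=c_{\mu,R}\;\psi'_{\mu'}(\lambda')\;\E e^{-A},\qquad
A=\half|\alpha_i|^2\int_0^\infty e^{\eta(Z_t)-\alpha_i(\lambda''+X''_t+\mu''t)}\,dt .
\end{equation}
Here $Z$ is the Whittaker process of $G'$ with drift $\mu'$, started at $\lambda'$ and independent of $X''$.

By (F2), $e^{\eta(Z_t)}$ is a coordinate of $bB_t^{(\mu')}v_\eta$, where $v_\eta$ is a highest vector of weight $\eta$. The element $b$ is independent of $B_t^{(\mu')}$, with law $e^{\langle\mu',\wt\rangle}K'_{\lambda'}/\Psi'_{\mu'}(\lambda')$. By induction and $\Psi'_{\mu'}\ge1$, the expectation $\E\|b\|$ is bounded uniformly in $\lambda'$.

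The norm of $N_t$ is bounded by a polynomial in the integrals $\int_0^te^{-\alpha_j(X'_s+\mu's)}ds$. These only increase when the dominant drift $\mu'$ is removed. Therefore
$$\E\|B_t^{(\mu')}v_\eta\|\le C_0\,e^{(\eta(\mu')+C_0)t},$$
with $C_0$ independent of $\mu$. Since $\eta(\mu')-\alpha_i(\mu'')=-k$, the integrand of $A$ has expectation at most $C_{\mu,R}\,e^{(C_1-k)t}$, with $C_1$ independent of $\mu$.

For $k>C_1$, it follows that $\E A$ is bounded uniformly in $\lambda'$. By Jensen's inequality, $\E e^{-A}$ lies between a positive constant and $1$. Now use the Cauchy--Schwarz inequality $\psi_\mu^2\le\psi_0\psi_{2\mu}$ and \eqref{eq:levi}:
$$\Psi_\mu(\lambda)\le\frac{\psi_{2\mu}(\lambda)}{\psi_\mu(\lambda)}
\le C_2\,\frac{\psi'_{2\mu'}(\lambda')}{\psi'_{\mu'}(\lambda')}\le C_2\,\Psi'_{2\mu'}(\lambda').$$
By induction, $\Psi_\mu$ is bounded by some $M$ on $\afrak\cap\{|y|=R\}$.

\emph{Step 2: the case $|y|<R$.} Run the Whittaker process $\Lambda$ with drift $\mu$ from $\lambda$. Its law is absolutely continuous with respect to that of $\lambda+X^{(\mu)}$. So it reaches $\{|y|=R\}$ at a finite time $\tau$. Since
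$$\Lc_\mu(1/\Psi_\mu)=-\half|\mu|^2/\Psi_\mu,$$
the process $1/\Psi_\mu(\Lambda_t)$ is a positive supermartingale. Hence $1/\Psi_\mu(\lambda)\ge\E[1/\Psi_\mu(\Lambda_\tau)]\ge1/M$.
\end{proof}

\section{The process on the orthant}
\label{section:completion}

\begin{proof}[Proof of Theorem \ref{thm:completion}]
Let $\lambda_n\in\afrak$ converge to $y\in Y$. By Proposition \ref{prop:estimate}, the measures $K_{\lambda_n}$ are tight. Any limit point is a canonical probability measure carried by $\{\Delta=y\}$. By Proposition \ref{prop:rigidity}, the measure $e^{-f_B}\omega_y$ is finite and the limit point is $K_y$.

So $K_\lambda\to K_y$ whenever $\lambda\to y$ from the interior. Since the interior is dense, $y\mapsto K_y$ is continuous on $Y$. The bounds of Proposition \ref{prop:estimate} extend to $\partial Y$ by Fatou's lemma. They give the uniform integrability needed for the continuity of $\Psi_\mu$.

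By Lemma \ref{lemma:convolution} and Proposition \ref{prop:rigidity}, the formula in (ii) holds exactly for
$$\delta_y\star\delta_{y'}=\Delta_*(K_y*K_{y'}).$$
Associativity, continuity and the unit come from the convolution on $B$. Commutativity follows from (F4) for interior points, and then everywhere by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:process}]
Let $p_t$ be the law of $B_t^{(0)}$, and $m_t=\Delta_*p_t$. By (F2), $p_t=\int K_z\,m_t(dz)$. Hence
\begin{equation}
\label{eq:intertwining}
K_y*p_t=\int K_z\,Q_t(y,dz),\qquad Q_t(y,\cdot)=\delta_y\star m_t .
\end{equation}
The law of $B_t^{(\mu)}$ is $e^{\langle\mu,\wt\rangle-t|\mu|^2/2}p_t$, and $\wt$ is a homomorphism. So \eqref{eq:intertwining} also holds for this law, with $K^\mu$ in place of $K$ and with the kernel
$$Q^\mu_t(y,dz)=e^{-t|\mu|^2/2}\,\frac{\Psi_\mu(z)}{\Psi_\mu(y)}\,Q_t(y,dz).$$
Together with $\Delta_*K_y^\mu=\delta_y$, this is the intertwining criterion of Rogers and Pitman \cite{RP}. It gives the Markov property and the conditional law.

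By (T1), $\Lambda_t\in\afrak$ for $t>0$, and (F2) identifies the generator. For bounded continuous $F$, the function $Q^\mu_tF(y)$ is jointly continuous in $(t,y)$, by Theorem \ref{thm:completion}. It vanishes at infinity if $F$ does, by \eqref{eq:monotone}. This proves (i).

For (ii), inequality \eqref{eq:monotone} gives a constant $c>0$ with
$$n_1(|y|>R)\ge c\,n_s(|y|>R)\qquad(0<s<1,\ R>0).$$
So the $n_s$ are tight on $Y$. If $n$ is a limit point as $s\to0$, then $n_t=nQ_t^\mu$ by joint continuity. Letting $t\to0$ shows that $n$ is unique.
\end{proof}

\section{Positive eigenfunctions}
\label{section:martin}

Put $\Lc=\Lc_0$ and $\pi=\psi_0^2\,d\lambda$. The semigroup $Q_t$ is symmetric with respect to $\pi$. For $t>0$, each $Q_t(y,\cdot)$ has a positive density on $\afrak$. With $v=u/\psi_0$, the equation $Hu=Eu$ becomes $\Lc v=Ev$. A nonnegative function $v$ satisfying it is called a \emph{solution}. It is \emph{invariant} if $Q_tv=e^{Et}v$ for all $t$. By parabolic regularity, any finite nonnegative function with this last property is a solution.

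\subsection{Limits inside the chamber}

\begin{lemma}
\label{lemma:limit}
Let $v$ be a nonzero solution, and $\lambda_n=n\rho^\vee$. Then $E\ge0$. Along a subsequence, locally uniformly in $x$,
$$\frac{v(\lambda_n+x)}{v(\lambda_n)}\longrightarrow\int e^{\langle\mu,x\rangle}\sigma(d\mu),$$
where $\sigma$ is a probability measure on $\{|\mu|^2=2E\}$. Moreover, for each $z\in Y$, the translate of $\delta_{\lambda_n}\star\delta_z$ by $-\lambda_n$ converges to the law of $\wt$ under $K_z$.
\end{lemma}

\begin{proof}
The potentials $V(\lambda_n+\cdot)$ tend to $0$ locally uniformly. By Harnack's inequality and elliptic estimates, a subsequence of $u(\lambda_n+\cdot)/u(\lambda_n)$ converges in $C^1_{loc}$ to a positive solution of $\half\nabla^2h=Eh$. Such a solution exists only for $E\ge0$, and is then a mixture of the $e^{\langle\mu,\cdot\rangle}$ with $|\mu|^2=2E$.

For $u=\psi_0$, every such limit is $1$. This proves the first assertion, and shows that $\nabla\log\psi_0(\lambda_n)\to0$.

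Write $b\in\Bc_\lambda$ as $u_1\bar w_0e^\lambda u_2$. The factor $u_2\in U$ is totally positive \cite{Chh}. Right multiplication by $e^{s\rho^\vee}$ maps $\Bc_\lambda$ to $\Bc_{\lambda+s\rho^\vee}$. It preserves the reference measures, fixes $u_1$, and multiplies $\chi(u_2)$ by $e^{-s}$. Hence
$$\int\chi(u_2)\,dK_\lambda=\partial_{\rho^\vee}\log\psi_0(\lambda).$$
By the transpose of (T2), $u_2\to1$ in probability under $K_{\lambda_n}$. Finally, $\Delta_i(bb')e^{-\omega_i(\lambda)}$ is the highest diagonal coefficient of $u_2b'$, which tends to $e^{\omega_i(\wt b')}$.
\end{proof}

From now on, $E\ge0$.

\begin{proposition}
\label{prop:invariant}
Every invariant solution equals $\int_{S_E}\Psi_\mu\,\sigma(d\mu)$ for a unique finite measure $\sigma$.
\end{proposition}

\begin{proof}
Solutions normalized at a point form a compact convex set. By Choquet's theorem, each is a barycenter of minimal ones. Every solution satisfies $Q_tv\le e^{Et}v$, because $e^{-Et}v(\Lambda_t)$ is a positive local martingale. So almost all the minimal components of an invariant solution are invariant. The mixtures of the $\Psi_\mu$, $\mu\in S_E$, form a closed convex cone. For existence, we may therefore assume that $v$ is minimal and invariant.

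For a compact set $A\subset\afrak$, put
$$v_A(\lambda)=\int_A(\delta_\lambda\star\delta_z)(v)\,m_1(dz)\ \le\ Q_1v(\lambda)=e^Ev(\lambda).$$
Since $\star$ is commutative, $v_A$ is invariant. By minimality, $v_A=c(A)v$.

Commutativity also gives $\int_{A'}v_A\,dm_1=\int_Av_{A'}\,dm_1$. Hence $c(A)=c\int_Av\,dm_1$ for a constant $c$. Now write $c(A)=v_A(\lambda_n)/v(\lambda_n)$, and apply Lemma \ref{lemma:limit} and Fatou's lemma:
$$c\int_Av\,dm_1\ \ge\ \int_A\Big(\int\Psi_\mu(z)\,\sigma(d\mu)\Big)m_1(dz).$$
As $A$ is arbitrary, $cv$ dominates the nonzero solution $\int\Psi_\mu\,\sigma(d\mu)$. By minimality, the two are proportional. By $W$-invariance, we can move $\sigma$ to $S_E$.

For uniqueness, let $\P^\mu$ be the law of the Whittaker process with drift $\mu\in\bar C$, started at $0\in Y$. Then
$$\omega_i(\Lambda_t)=\omega_i(X_t^{(\mu)})+\log\Delta_i(N_t).$$
By (T3), $\Delta_i(N_t)$ is nondecreasing. It is bounded by a polynomial in the integrals $\int_0^te^{-\alpha_j(X^{(\mu)}_s)}ds$, which are $e^{o(t)}$. So $\Lambda_t/t\to\mu$ almost surely.

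Up to time $t$, the measure $\int\P^\mu\sigma(d\mu)$ has density $e^{-Et}v(\Lambda_t)$ with respect to $\P^0$. It is therefore determined by $v$, and $\sigma$ is its image under $\lim\Lambda_t/t$.
\end{proof}

\subsection{Sources on the boundary}

Write $G_s=\int_0^se^{-Et}Q_t\,dt$ for $s\le\infty$. The next lemma prevents mass from entering $Y$ from infinity.

\begin{lemma}
\label{lemma:widder}
There is $s>0$ with the following property. Let $F\in C_c(Y)$, and let $F_0\in C_c(\afrak)$ be nonnegative and nonzero. Then
$$\sup_{t\le s}|Q_tF(y)|=o\big(G_\infty F_0(y)\big)\qquad\text{as }|y|\to\infty.$$
\end{lemma}

\begin{proof}
Put $\ell=\log|y|$. Since $\psi_0$ is log-concave, Wang's Harnack inequality \cite{Wang} gives
$$\big(Q_t\sqrt{F_0}\,(\lambda')\big)^2\le Q_tF_0(\lambda)\;e^{|\lambda-\lambda'|^2/t}\qquad(\lambda,\lambda'\in\afrak).$$
Take $\lambda'=\lambda-c_0\ell\rho^\vee$, with $c_0=\max_i1/\omega_i(\rho^\vee)$. This point lies in the compact set $\{|y|\le1\}$. On that set, $Q_t\sqrt{F_0}$ is bounded below for $t\in[1,2]$, by Theorem \ref{thm:process}. Hence
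$$G_\infty F_0(y)\ge c\,e^{-c_1\ell^2}$$
for large $\ell$, where $c>0$ and $c_1$ depends only on the root system. The bound on $Q_tF_0$ extends to $\partial Y$ by continuity, so this holds there too.

Suppose that $F$ is supported in $\{|y|\le R\}$. For $\ell>\log R$ and $t\le s$, inequality \eqref{eq:monotone} gives
$$|Q_tF(y)|\le\|F\|_\infty\exp\Big(-\frac{(\ell-\log R)^2}{2s\max_i|\omega_i|^2}\Big).$$
It suffices to take $s$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:martin}]
The case $E<0$ is in Lemma \ref{lemma:limit}.

\emph{The Green functions.} For nonnegative $F\in C_c(\afrak)$, the function $G_\infty F$ is bounded on $Y$. This is clear if $E>0$. If $E=0$, use $\psi_0F\le cV$ and $\int_0^\infty e^{tH}V\,dt\le1$. These bound $G_\infty F$ on the support of $F$, hence everywhere by the strong Markov property.

For $F\in C_c^\infty(\afrak)$, Dynkin's formula extends to $Y$ by continuity. It gives $G_\infty(E-\Lc)F(y)=F(y)$, which is $0$ for $y\in\partial Y$. So $g_E(y,\cdot)$ is a weak solution of $Hu=Eu$, and is therefore smooth and positive.

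\emph{Existence.} Let $v$ be a solution, and $v_t=e^{-Et}Q_tv$. The function $t\mapsto v_t$ is nonincreasing, and right-continuous by Fatou's lemma. Its limit $v_\infty$ is invariant. Consider the positive measures
$$n_\varepsilon=\varepsilon^{-1}(v-v_\varepsilon)\,\pi .$$
By the symmetry of $Q_t$, for $s\le\infty$,
\begin{equation}
\label{eq:telescope}
n_\varepsilon G_s=\Big(\frac1\varepsilon\int_0^\varepsilon(v_t-v_{s+t})\,dt\Big)\pi .
\end{equation}
In particular, $n_\varepsilon(G_\infty F_0)\le\pi(vF_0)$ for $F_0$ as in Lemma \ref{lemma:widder}. The function $G_\infty F_0$ is positive and lower semicontinuous on $Y$. So along a sequence $\varepsilon\to0$, the $n_\varepsilon$ converge vaguely to a Radon measure $m$ on $Y$.

We check that $m$ is carried by $\partial Y$. Take $F\ge0$ in $C_c^\infty(\afrak)$. Outside its support, $F-e^{-E\varepsilon}Q_\varepsilon F$ is nonpositive. Hence
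$$n_\varepsilon(F)=\int v\,\frac{F-e^{-E\varepsilon}Q_\varepsilon F}{\varepsilon}\,d\pi
\le\int v\,(E-\Lc)F\,d\pi+o(1)=o(1).$$

Now take $s$ as in Lemma \ref{lemma:widder}. For $F\in C_c(\afrak)$, the function $G_sF$ is continuous on $Y$, and is $o(G_\infty F_0)$ at infinity. So $n_\varepsilon(G_sF)\to m(G_sF)$. By \eqref{eq:telescope},
$$mG_s=(v-v_s)\pi .$$
Apply $e^{-Eks}Q_{ks}$ and sum over $k\ge0$. This gives $mG_\infty=(v-v_\infty)\pi$. Together with Proposition \ref{prop:invariant} for $v_\infty$, it is \eqref{eq:martin}.

\emph{Uniqueness.} In any representation \eqref{eq:martin}, the first term is $\psi_0v_\infty$. So $\sigma$ is unique by Proposition \ref{prop:invariant}. The second term gives $n_\varepsilon=\varepsilon^{-1}mG_\varepsilon$. For $F\in C_c(Y)$, the functions $\varepsilon^{-1}G_\varepsilon F$ converge to $F$. By Lemma \ref{lemma:widder}, they are dominated by a multiple of the $m$-integrable function $G_\infty F_0$. Thus $m$ is the vague limit of the $n_\varepsilon$, and is determined by $u$.
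\end{proof}

\section{Markov kernels and semigroups}
\label{section:dynamics}

Note that $\widehat m$ is the characteristic function of $\wt$ under $\int K_y\,m(dy)$. In particular, $\widehat{m\star m'}=\widehat m\,\widehat{m'}$.

\begin{lemma}
\label{lemma:levy}
A probability measure $m$ on $Y$ is determined by $\widehat m$. If a sequence of such transforms converges pointwise to a function continuous at $0$, then the measures converge weakly.
\end{lemma}

\begin{proof}
By (F5), the density of $Q_t(y,\cdot)$ with respect to $\pi$ is
$$\int e^{-t|\xi|^2/2}\,\Psi_{\ii\xi}(y)\,\Psi_{-\ii\xi}(\lambda)\,s(\xi)\,d\xi$$
for $y\in\afrak$. Since $|\Psi_{\ii\xi}|\le1$, this extends to $y\in Y$ by continuity. So $\widehat m$ determines $mQ_t$, and hence $m$, by letting $t\to0$.

In the second assertion, the laws of $\wt$ are tight by L\'evy's continuity theorem. Lemma \ref{lemma:rankone}(iii) gives tightness on $Y$, and the first assertion identifies the limit.
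\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bochner}]
(i) The kernel $\delta_\lambda\star m$ is carried by $\afrak$, by \eqref{eq:monotone}. It has the stated eigenvalues.

Conversely, suppose that $P\Psi_{\ii\xi}=\phi(\xi)\Psi_{\ii\xi}$. Evaluating at one point shows that $\phi$ is continuous near $0$. The transform of $P(\lambda,\cdot)$ is $\phi(\xi)\Psi_{\ii\xi}(\lambda)$. It tends to $\phi(\xi)$ as $\lambda$ tends to the vertex $0\in Y$. By Lemma \ref{lemma:levy}, $\phi=\widehat m$ for a unique $m$. The measures $P(\lambda,\cdot)$ and $\delta_\lambda\star m$ then have the same transform, so they are equal.

(ii) The function $\theta$ is continuous, and tends to $1$ at infinity by Lemma \ref{lemma:rankone}(iii). It vanishes only at $0$. Indeed, if $\wt=0$ almost surely, then all $\kappa_i$ vanish by Lemma \ref{lemma:rankone}(i), so $b=1$.

Let $q_y$ be the covariance form of $\wt$ under $K_y$. This law is $W$-invariant and log-concave, as both properties pass to weak limits. By Borell's inequality \cite{Borell}, its third absolute moment is $O((\operatorname{tr}q_y)^{3/2})$. Hence, as $y\to0$,
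\begin{equation}
\label{eq:expansion}
\theta(y)\sim\operatorname{tr}q_y,\qquad 1-\Psi_{\ii\xi}(y)=\half q_y(\xi)+o(\theta(y)).
\end{equation}

Given the semigroup, (i) provides measures $n_t$ with $\widehat n_t=e^{-t\eta}$. The corresponding laws of $\wt$ are the marginals of a L\'evy process $Z$ in $\afrak$. For any L\'evy process,
$$\sup_{t\le1}\frac{\E(1\wedge|Z_t|^2)}t<\infty,\qquad
\lim_{M\to\infty}\sup_{t\le1}\frac{\P(|Z_t|>M)}t=0 .$$
For each $M$, we have $K_y(|\wt|>M)\ge\half$ when $|y|$ is large. So the measures $t^{-1}\theta n_t$, $t\le1$, are bounded and tight. Take a limit point as $t\to0$, and write its restriction to $Y\setminus\{0\}$ as $\theta\Pi$. We have
$$\eta(\xi)=\lim_{t\to0}\frac1t\int(1-\Psi_{\ii\xi})\,dn_t .$$
Split the integral at $|y|=\varepsilon$, and use \eqref{eq:expansion}. Letting $\varepsilon\to0$, we find that $\eta-\int(1-\Psi_{\ii\xi})\,d\Pi$ is a pointwise limit of nonnegative $W$-invariant quadratic forms. So it is such a form.

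Conversely, $q$ is a nonnegative combination of the norms squared on the simple factors. Thus $e^{-tq/2}$ is the transform of a product of the Brownian laws of these factors. If $\Pi$ is finite, the remaining factor of $e^{-t\eta}$ is the transform of a compound Poisson law for $\star$. A general $\Pi$ is handled by truncation, \eqref{eq:expansion} and Lemma \ref{lemma:levy}. The resulting kernels form a semigroup, because their transforms multiply.
\end{proof}

\end{document}
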